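\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\veps}{\varepsilon}
\newcommand{\wti}{\widetilde}
\newcommand{\hatt}{\widehat}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
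\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotic stability of dispersion managed solitons]
{Asymptotic stability of dispersion managed solitons and soliton trains for general dispersion profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For positive average dispersion and every non-trivial dispersion profile, the ground states of small mass of the
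dispersion management equation are asymptotically stable. The same is true of any finite train of them with distinct
velocities, even when it is accompanied by arbitrarily large radiation. The soliton parameters converge, and the
radiation decays like $t^{-1/2}$, undergoes modified scattering, and has a spectrum which vanishes at the carrier
frequency of each soliton. As a consequence, the initial data which resolve in this way into solitons and radiation
form an open set. No spectral hypothesis is made.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of solutions of the dispersion management, or Gabitov--Turitsyn, equation
\begin{equation}\label{eq:GT0}
 i\partial_t u=-d_{\mathrm{av}}\partial_x^2u-Q(u),\qquad
 Q(f):=\int T_r^{-1}\big[\,|T_rf|^2\,T_rf\,\big]\,\mu(dr),
\end{equation}
on the real line, where $T_r=e^{ir\partial_x^2}$ and $\mu$ is a probability measure.

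The equation comes from fiber optics, where $t$ is the distance along the fiber and $x$ is the retarded time. Suppose
that the local dispersion of the fiber is $d_{\mathrm{av}}+\veps^{-1}d_0(t/\veps)$, with $d_0$ periodic and of mean
zero. Averaging the cubic Schr\"odinger equation over the fast oscillation gives \eqref{eq:GT0}, see
\cite{GT,AB,ZGJT}, and $\mu$ is the distribution, over one period, of the values of a primitive $D$ of $d_0$.
Adding a constant $c$ to $D$ only replaces $u$ by $T_{-c}u$, so we take $D$ to have mean zero. We assume
$d_{\mathrm{av}}>0$. After rescaling $t$ and the amplitude, the equation is then
\begin{equation}\label{eq:GT}
 i\partial_t u=-\partial_x^2u-2Q(u).
\end{equation}
A dispersion managed soliton is a solution $e^{i\omega t}\phi$, so that
\begin{equation}\label{eq:sol}
 -\phi''+\omega\phi=2Q(\phi).
\end{equation}
Equation \eqref{eq:GT} is Galilean invariant. With
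\[
 (g_{p,y,\gamma}f)(x):=e^{i\gamma+ip(x-y)}f(x-y),
\]
each soliton gives the traveling waves $g_{p,\,y+2pt,\,\gamma+(\omega+p^2)t}\,\phi$. In optics $p$ is the carrier
frequency, and a signal in several wavelength channels is a sum of such waves with different $p$.

A good deal is known about the stationary problem. Ground states were constructed in \cite{ZGJT}, and for vanishing
average dispersion in \cite{Kunze,HL}. Their exponential decay, predicted by Lushnikov \cite{Lu}, was proved in a model
case in \cite{EHL} and for general dispersion profiles by Green and Hundertmark \cite{GH}. The tails matter because
one wants to know whether pulses survive their interaction with each other and with radiation over long distances.
On this dynamical question much less has been proved. The set of ground states is orbitally stable
\cite{ZGJT,HKS,CHL}, and small localized solutions, which contain no soliton, undergo modified scattering \cite{MVH}.
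We know of no earlier result showing that a perturbed dispersion managed soliton settles down to a soliton.
We prove this here, for any number of solitons of small mass and with no smallness condition on the radiation.

\begin{ass}[Assumptions on $\mu$]\label{ass}
The probability measure $\mu$ has compact support and mean zero, and $\mu\neq\delta_0$. We write $I$ for the convex hull
of its support and $|I|$ for the length of $I$.
\end{ass}

\begin{rem}
Every locally integrable periodic profile $d_0\neq0$ of mean zero gives such a measure. This includes the two-step map,
for which $\mu$ is uniform on $I$, and all profiles in \cite{GH}. The excluded measure $\delta_0$ is the fiber without
dispersion management, for which \eqref{eq:GT} is integrable.
\end{rem}

The dimensionless strength of the dispersion map, as seen by a soliton, is $\omega|I|$. Proposition \ref{prop:regular}
provides a universal constant $\veps_0>0$ and, for $0<\omega|I|<\veps_0$, a smooth family $\phi_\omega$ of even Schwartz
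solutions of \eqref{eq:sol}. Up to phase and translation it contains every ground state of sufficiently small mass.
We call $(\omega_j,p_j)_{j=1}^N$ \emph{admissible} if $0<\omega_j|I|<\veps_0$ and the $p_j$ are distinct. For
$\Lambda=(\omega_j,p_j,y_j,\gamma_j)_{j=1}^N$ put
\[
 \Phi_\Lambda:=\sum_{j=1}^N g_{p_j,y_j,\gamma_j}\phi_{\omega_j}.
\]
We work in $\Sigma:=\{f\in H^1:\,xf\in L^2\}$, where \eqref{eq:GT} is globally well-posed. Let $\|\cdot\|$ be the
$L^2$ norm, $\hatt f(k)=(2\pi)^{-1/2}\int e^{-ikx}f\,dx$, and $J_t:=x+2it\partial_x=T_txT_{-t}$. The quantity
\begin{equation}\label{eq:calX}
 \calX_t(\Lambda,w):=\|J_tw\|+\sum_{j=1}^N\big(t\,|w(y_j)|+|y_j-2p_jt|\big)
\end{equation}
measures how far $\Phi_\Lambda+w$ is from an outgoing configuration at time $t$.

\begin{definition}\label{def:resolve}
A solution $u\in C(\R,\Sigma)$ of \eqref{eq:GT} \emph{resolves into $N$ solitons and radiation} if there are $t_0>0$ and $C$
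such that $u(t)=\Phi_{\Lambda(t)}+w(t)$ for $t\ge t_0$, with the following properties.
\begin{enumerate}
\item[(i)] There are admissible $(\omega_j^+,p_j^+)_{j=1}^N$ and real numbers $y_j^+,\gamma_j^+$ with
\begin{align*}
 |\omega_j(t)-\omega_j^+|+|p_j(t)-p_j^+|&\le Ct^{-4/3},\\
 |y_j(t)-y_j^+-2p_j^+t|+\big|\gamma_j(t)-\gamma_j^+-\big(\omega_j^++(p_j^+)^2\big)t\big|&\le Ct^{-1/3}.
\end{align*}
\item[(ii)] There is a continuous $A\in L^2\cap L^\infty$ with $A(p_j^+)=0$ for all $j$, such that
\[
 w(t,x)=(2it)^{-1/2}\,e^{ix^2/4t+i|A(x/2t)|^2\log t}\,A(x/2t)+w_{\mathrm{err}}(t,x)
\]
and $\|w_{\mathrm{err}}(t)\|+t^{1/2}\|w_{\mathrm{err}}(t)\|_\infty\le Ct^{-1/6}$.
\item[(iii)] One has $\|w(t)\|_{H^1}+\|\hatt w(t)\|_\infty\le C$, and $\calX_t(\Lambda(t),w(t))=O(t^\delta)$ for every $\delta>0$.
\end{enumerate}
\end{definition}

Our main result says that a solution which has approximately resolved at one late time does resolve.

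\begin{thm}[Asymptotic stability]\label{thm:main}
Let $\mu$ satisfy Assumption \ref{ass}, let $N\ge0$ and $M>0$ be arbitrary, and let $\calP$ be a compact set of
admissible parameters. There are $t_*,C>0$, depending only on $\mu$, $\calP$ and $M$, with the following property.
Let $u\in C(\R,\Sigma)$ solve \eqref{eq:GT}. Assume that $u(t_0)=\Phi_\Lambda+w_0$ for some $t_0\ge t_*$, where
$(\omega_j,p_j)_{j=1}^N\in\calP$ and
\begin{equation}\label{eq:hyp}
 \|w_0\|_{H^1}+\|\hatt w_0\|_\infty\le M,\qquad \calX_{t_0}(\Lambda,w_0)\le t_0^{1/100}.
\end{equation}
Then $u$ resolves into $N$ solitons and radiation, with these $t_0$ and $C$, and
\begin{equation}\label{eq:close}
 |\omega_j^+-\omega_j|+|p_j^+-p_j|\le Ct_0^{-99/100},\qquad
 \big\||A|-|\hatt w_0|\big\|_{L^2\cap L^\infty}\le Ct_0^{-1/6}.
\end{equation}
\end{thm}

\begin{cor}\label{cor:main}
Let $\mu$ satisfy Assumption \ref{ass}.
\begin{enumerate}
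\item[a)] For each $N$, the initial data whose solutions resolve into $N$ solitons and radiation form a non-empty open subset of $\Sigma$.
\item[b)] Let $0<\omega|I|<\veps_0$. If $\|u(0)-\phi_\omega\|_\Sigma$ is small enough, then $u$ resolves into one soliton and
radiation. As $u(0)\to\phi_\omega$ one has $\omega^+\to\omega$, $p^+\to0$, and $A\to0$ in $L^2\cap L^\infty$.
\item[c)] Let $(\omega_j,p_j)_{j=1}^N$ be admissible and let $\hatt h\in C_0^\infty(\R\setminus\{p_1,\dots,p_N\})$ be of any size.
There are resolving solutions for which $(\omega_j^+,p_j^+)$ is arbitrarily close to $(\omega_j,p_j)$ and $|A|$ is arbitrarily
close to $|\hatt h|$ in $L^2\cap L^\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
For c) take $y_j=2p_jt_0$ and $w_0=T_{t_0}h$. Then $\|J_{t_0}w_0\|=\|xh\|$, and $t_0w_0(y_j)\to0$ by non-stationary
phase, so \eqref{eq:hyp} holds for large $t_0$. For a), let $u$ resolve. Choose for $\calP$ a neighborhood of
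the limiting parameters, and choose $M$ larger than the bound in (iii). Then \eqref{eq:hyp} holds with strict inequalities
at every late time. By continuity of the flow in $\Sigma$, it holds at any such time for all nearby solutions.
Part b) is the special case $u=e^{i\omega t}\phi_\omega$. Its last claim follows from \eqref{eq:close}, since $t_0$ may be
taken arbitrarily large.
\end{proof}

\begin{rems}
(i) The restriction $\omega|I|<\veps_0$ is used only to verify the two linear estimates of Definition \ref{def:regular}.
The theorem holds, with the same proof, for solitons of any mass which satisfy them. We do not treat strong maps.
Lakoba and Pelinovsky \cite{LP} found, by non-rigorous methods, that internal modes appear above a threshold
in the map strength, and then the rates in Definition \ref{def:resolve} should not be expected.

(ii) We do not claim that every solution resolves. Also, the theorem concerns the averaged equation. In the equation
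before averaging the solitons are expected to lose energy slowly, see \cite{PY}.
\end{rems}

For local nonlinear Schr\"odinger equations on the line, asymptotic stability goes back to Buslaev and Perelman \cite{BP},
who needed a nonlinearity of high order. A cubic nonlinearity is long range. The closest result to ours is that
of Collot and Germain \cite{CG}, who use the distorted Fourier transform to treat a local cubic term, one soliton, and
small radiation, under spectral assumptions. Martel \cite{Martel} proved local convergence for a cubic--quintic
equation. For several solitons, Perelman \cite{Pe} and Chen and Moutinho \cite{CM} obtain asymptotic stability
for short range nonlinearities and small radiation, and \cite{MMT} gives orbital stability under conditions on the
nonlinearity and the velocities. In the integrable case, resolution with large radiation is known by inverse scattering
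\cite{BJM}. None of these results applies to the non-local equation \eqref{eq:GT}, whose linearization is not
a differential operator.

The proof has three parts.

First, the soliton of the integrable equation has a resonance at the edge of the continuous spectrum. We show that
\emph{every} weak dispersion map removes it without creating an eigenvalue. The deciding coefficient is $224/15$ times the
variance of the rescaled measure $\mu$. This confirms the picture of \cite{LP} for weak maps. For edge bifurcations under local perturbations see
\cite{PKA,CoGu}.

Second, we extend the pseudoconformal law of Ginibre and Velo \cite{GV} to a neighborhood of a soliton train. The
linearized flow conserves a non-negative quadratic form which differs from $\|w'\|^2$ only near the soliton. Adding these
differences to $\|J_tw\|^2$ gives an almost conserved quantity. Since $J_t$ is Galilean invariant, one functional serves all
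solitons, whatever their velocities. A vector field adapted to a fixed potential was used in \cite{CGV}. The errors
are controlled by Kato smoothing after a spatial cut-off, a device which we take from Cuccagna and Maeda \cite{CuMa}.

Third, the energy estimate of Hayashi and Naumkin \cite{HN} loses a power of $t$ which grows with the size of the radiation.
We replace it by an estimate which loses only logarithms. The slow growth of the underlying linear system is
known from \cite{BV} and from work on wave operators for large final states \cite{KM,SW}.

Section \ref{sec:linear} contains the estimates near one soliton and Section \ref{sec:large} the estimate for large
radiation. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. The solitons are constructed, and their spectrum is
analyzed, in Appendix \ref{app}.

\section{A-priori estimates near a soliton}\label{sec:linear}

We begin with notation. The scalar product $\la\cdot,\cdot\ra$ is anti-linear in the first entry, and
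$(f,g):=\re\la f,g\ra$. We put $P=-i\partial_x$, $\la x\ra=(1+x^2)^{1/2}$, $\rho=\la x\ra^{-2}$, and
$\calN(f)=|f|^2f$. For $n\ge1$ the space $\Sigma^n=\{f\in H^n:\,x^nf\in L^2\}$ is an algebra on which
$T_r$ is bounded, locally uniformly in $r$. Together with the conservation of $\|u\|^2$ and of the energy
$\|u'\|^2-\int\|T_ru\|_4^4\,\mu(dr)$, this gives global well-posedness in $\Sigma^n$ and a uniform bound in $H^1$.
For $g=g_{p,y,\gamma}$ we have
\begin{equation}\label{eq:comm}
 T_rJ_t=J_{t+r}T_r,\quad g^{-1}J_tg=J_t+y-2pt,\quad T_rg=g_{p,y+2rp,\gamma+rp^2}T_r,\quad Q(gf)=gQ(f).
\end{equation}
Since $Q$ is non-local, the natural local norm is
\[
 \|f\|_\loc^2:=\|\rho f\|^2+\int\|\rho T_rf\|^2\,\mu(dr).
\]

Let $\omega\mapsto\phi=\phi_\omega\in\calS(\R)$ be a smooth family of even solutions of \eqref{eq:sol}, with $\omega>0$ and
$\partial_\omega\|\phi\|^2\ne0$. With $U_r=T_r\phi$, the linearized equation is $i\partial_tf=Lf$, where
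\[
 L=P^2+\omega-W,\qquad W=\int T_{-r}V_rT_r\,\mu(dr),\qquad V_rf=4|U_r|^2f+2U_r^2\bar f.
\]
These operators are real-linear and symmetric for $(\cdot,\cdot)$. Let $\Xi=\Xi_\omega$ be the real span of
$i\phi$, $ix\phi$, $\phi'$ and $\partial_\omega\phi$. The symmetries give $L\Xi\subset i\Xi$. The form $(\cdot,i\,\cdot)$ is
non-degenerate on $\Xi$, by parity and since $\partial_\omega\|\phi\|^2\ne0$.

We complexify by $\vec f=2^{-1/2}(f,\bar f)^{\mathsf T}$, and denote the resulting operators on $L^2(\R,\C^2)$ by
$\calL$, $\calW$, $\calV_r$ and $\calT_r=\diag(T_r,T_{-r})$. For vectors, $\|\cdot\|_\loc$ is defined with $\calT_r$.
Let $\sigma_1,\sigma_3$ be the Pauli matrices and $\calH=\sigma_3\calL$. Let $\Pi_d$ be the projection onto the complex span
of the $\vec\xi$, $\xi\in\Xi$, along the orthogonal complement of the $\sigma_3\vec\xi$, and let $\Pi_c=1-\Pi_d$. Both
commute with $\calH$, both are bounded for $\|\cdot\|_\loc$, and $\Pi_c^*\sigma_3=\sigma_3\Pi_c$. Put
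$R(z)=(\calH-z)^{-1}\Pi_c$.

\begin{definition}\label{def:regular}
The family $\phi_\omega$ is \emph{regular} if the following two bounds hold locally uniformly in $\omega$:
\begin{alignat}{2}
 (f,Lf)&\gtrsim\|f\|_{H^1}^2 &&\quad\text{if }(f,i\xi)=0\text{ for all }\xi\in\Xi,\label{eq:R1}\\
 \|\rho\,\calT_rR(z)\calT_{-r'}F\|&\lesssim\|F\|_1&&\quad\text{if }r,r'\in I,\ \ 0<|\im z|\le1,\ \ F\in L^1\cap L^2.\label{eq:R2}
\end{alignat}
\end{definition}

The resolvent in \eqref{eq:R2} exists as soon as \eqref{eq:R1} holds. Indeed, $\Pi_cH^1$ is then a Hilbert space for
$\la\cdot,\cdot\ra_\calL:=\la\cdot,\calL\,\cdot\ra$, and $\calH$ is symmetric on it with domain $\Pi_cH^3$. It is self-adjoint,
since it differs from $\calH_0=\sigma_3(P^2+\omega)$ by the bounded operator $\calU=\sigma_3\calW$, so that $\calH-z$ is
invertible for large $|\im z|$. With $R_0=(\calH_0-z)^{-1}$ we have
\begin{equation}\label{eq:resid}
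 R=\Pi_cR_0+R\,\calU R_0=R_0\Pi_c+R_0\,\calU R,
\end{equation}
and the first identity extends $R(z)$ from $H^1$ to $L^2$.

\begin{prop}[Weak maps are regular]\label{prop:regular}
There is a universal $\veps_0>0$ such that, for every $\mu$ as in Assumption \ref{ass}, equation \eqref{eq:sol} has a
regular family of solutions $\phi_\omega$, $0<\omega|I|<\veps_0$. Every minimizer of the energy at sufficiently small
fixed mass is of the form $g_{0,y,\gamma}\phi_\omega$.
\end{prop}

The proof is independent of the nonlinear argument and is given in Appendix \ref{app}. In the rest of this
section the family is regular, $\omega$ lies in a compact set, and $t$ is large. The following norm of Hardy type is the one
which our pseudoconformal functional will control:
\[
 [f]_t:=|f(0)|+t^{-1}\big(\|f\|+\|J_tf\|\big).
\]

\begin{lem}\label{lem:hardy}
Let $f\in\Sigma$ and $r\in I$. Then
\begin{equation}\label{eq:hardy}
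 \|\la x\ra^{-1}f\|_{H^1}\lesssim[f]_t,\qquad |f(0)|\lesssim\|\rho f\|+t^{-1}\|J_tf\|,\qquad [T_rf]_{t+r}\simeq[f]_t.
\end{equation}
Moreover, let $1\le B\le t$, and let $\chi:\R\to[0,1]$ satisfy $\chi=1$ on $[-B,B]$ and $|\chi'|\lesssim B^{-1}$. Then
\begin{equation}\label{eq:tail}
 \|(1-\chi)f\|_\loc\lesssim B^{-1}[f]_t.
\end{equation}
\end{lem}

\begin{proof}
Since $J_t=e^{ix^2/4t}\,2it\partial_x\,e^{-ix^2/4t}$, we have $2t\big||f|'\big|\le|J_tf|$. This gives the second bound
in \eqref{eq:hardy} and, by Hardy's inequality, $\|\la x\ra^{-1}f\|\lesssim[f]_t$. The identity $2tP=x-J_t$ then gives the first bound.
Next, $T_r(x+i)h=(x+i)T_rh-2rT_rPh$ shows that
\begin{equation}\label{eq:Tr}
 \|\la x\ra^{-1}T_{\pm r}f\|\lesssim\|\la x\ra^{-1}f\|_{H^1}.
\end{equation}
With the first two bounds and \eqref{eq:comm}, this gives the third.

For \eqref{eq:tail} use the same identity with $h=(1-\chi)f/(x+i)$. By \eqref{eq:Tr} and $2tPh=xh-J_th$,
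\[
 \|\rho T_r(1-\chi)f\|\lesssim\|\la x\ra^{-1}h\|_{H^1}+t^{-1}\|h\|_{H^1}+t^{-1}\|J_th\|.
\]
Each term on the right is $O(B^{-1}[f]_t)$ by the first bound in \eqref{eq:hardy}.
\end{proof}

The coefficients of $V_r$ are Schwartz functions, so we also have
\begin{equation}\label{eq:Wbounds}
 \|Wf\|_\Sigma+\|(\partial_\omega W)f\|_\Sigma\lesssim[f]_t,\qquad \|\hatt{Wf}\|_{L^2\cap L^\infty}\lesssim\|f\|_\loc.
\end{equation}

The next lemma constructs the conserved kinetic energy of the radiation.

\begin{lem}[Energy of the radiation]\label{lem:b}
There is a real symmetric bilinear form $b$ on $L^2$ such that
\begin{align}
 |b(f,g)|&\lesssim\|f\|_\loc\|g\|_\loc,\label{eq:b1}\\
 \|f'\|^2+b(f,f)&\gtrsim\|\Pi_c\vec f\,\|_\loc^2&&(f\in H^1),\label{eq:b2}\\
 b(f,-iLf)&=-\big(f',i(Wf)'\big)&&(f\in H^2).\label{eq:b3}
\end{align}
\end{lem}

\begin{proof}
The operator $\calU R_0$ is compact on $H^1$, so the spectrum of $\calH$ on $\Pi_cH^1$ is discrete in $(-\omega,\omega)$.
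An eigenfunction with eigenvalue $\lambda$ in this interval satisfies $\psi=R_0(\lambda)\calU\psi\in L^1$ and
$R(z)\psi=(\lambda-z)^{-1}\psi$, which contradicts \eqref{eq:R2}. Hence $|\calH|\ge\omega$ on $\Pi_cH^1$, and \eqref{eq:R2} extends to
$z\in(-\omega,\omega)$. With $\psi=\Pi_c\vec f$ define
\[
 \calE(f):=\big\la\psi,(1-\omega|\calH|^{-1})\psi\big\ra_\calL,\qquad b(f,f):=\calE(f)-\|f'\|^2.
\]
The linearized flow conserves $\calE$. This is \eqref{eq:b3} for $f\in H^3$, and it extends to $H^2$ once \eqref{eq:b1} is known.

Since $\calL|\calH|^{-1}=\sigma_3\sgn\calH$, the form $b$ is given by the operator
\[
 -\calW-\calL\Pi_d-\omega\sigma_3\big(\sgn(\calH)\Pi_c-\sigma_3\big).
\]
The first two terms clearly obey \eqref{eq:b1}. For the third we use $\sgn\calH_0=\sigma_3$ and
$\sgn h=\lim_{n\to\infty}\pi^{-1}\int_{-n}^n(h-i\lambda)^{-1}d\lambda$. By \eqref{eq:resid},
\[
 \sgn(\calH)\Pi_c-\sigma_3=-\sigma_3\Pi_d+\frac1\pi\int_\R R_0(i\lambda)\big[\,\calU\Pi_c+\calU R(i\lambda)\,\calU\,\big]R_0(i\lambda)\,d\lambda.
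\]
By the spectral theorem and \eqref{eq:resid}, $R(i\lambda)$ is bounded on $L^2$ uniformly in $\lambda$. So the form of the operator in
brackets obeys \eqref{eq:b1} uniformly in $\lambda$. The operator $R_0(i\lambda)$ commutes with $\calT_r$, and its convolution kernel has
norm $O(\la\lambda\ra^{-1})$ in $L^1(\la x\ra^2dx)$. Thus $\|R_0(i\lambda)g\|_\loc\lesssim\la\lambda\ra^{-1}\|g\|_\loc$. The integral
converges, and \eqref{eq:b1} follows.

For \eqref{eq:b2} let $F$ be a test function, $r\in I$, and $\varphi=\Pi_c\sigma_3\calT_{-r}\rho F$. Then
$\la F,\rho\calT_r\psi\ra=\la\calH^{-1}\varphi,\psi\ra_\calL$. If $0<\lambda<\omega\le|h|$, then
\[
 \frac{1}{h^2(1-\lambda/|h|)}\le\frac1{h(h-\lambda)}+\frac1{h(h+\lambda)}.
\]
The Cauchy--Schwarz inequality therefore gives
\[
 |\la F,\rho\calT_r\psi\ra|^2\le\big\la\psi,(1-\lambda|\calH|^{-1})\psi\big\ra_\calL
 \sum_\pm\big\la F,\rho\calT_rR(\pm\lambda)\calT_{-r}\sigma_3\rho F\big\ra.
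\]
By \eqref{eq:R2} the sum is $O(\|F\|^2)$. Letting $\lambda\uparrow\omega$ yields $\|\rho\calT_r\psi\|^2\lesssim\calE(f)$.
\end{proof}

The bound $\|f\|_\loc\lesssim[f]_t$ improves by a power of $t$ after averaging in time. The proof only uses the equation
near the soliton, which is why other solitons will not interfere.

\begin{lem}[Improved local decay]\label{lem:decay}
Let $\tau$ be large and $\tau\le\tau'\le2\tau$. Assume that $f\in C([\tau,\tau'],\Sigma)$ solves $i\partial_tf=Lf+E$, with
$[f(t)]_t\le\delta$ and $\|\la x\ra^{-1}E(t)\|\le\tau^{-4/5}\delta$. Then
\[
 \int_\tau^{\tau'}\|\Pi_c\vec f(t)\|_\loc^2\,dt\lesssim\tau^{3/5}\delta^2.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:hardy} the integrand is $O(\delta^2)$. So we may discard a set of times of measure $O(\tau^{3/5})$, and we may
assume $\tau'-\tau\ge4\tau^{3/5}$. Take a cut-off $\theta\in C_0^\infty(\tau,\tau')$ with $\theta=1$ on
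$[\tau+\tau^{3/5},\tau'-\tau^{3/5}]$ and $\int\dot\theta^2\lesssim\tau^{-3/5}$. Let $B=\tau^{2/5}$ and
$\chi=\chi_1(x/B)$, where $\chi_1\in C_0^\infty(-2,2)$ is a cut-off equal to $1$ on $[-1,1]$. Then $v=\theta\chi f$ solves
\[
 (i\partial_t-L)v=F+\int T_{-r}F_r\,\mu(dr),
\]
where
\[
 F=i\dot\theta\chi f+\theta\big(\chi E+2\chi'f'+\chi''f+(1-\chi)Wf\big),\qquad F_r=-\theta\,V_rT_r(1-\chi)f.
\]
The Hilbert norms $\|F\|_B:=B^{-1/2}\|(B+|x|)F\|$ and $\|\la x\ra F\|$ both dominate the $L^1$ norm, uniformly in $B$.
From $2tP=x-J_t$ and $B^2\le\tau$ we get $\|f'\|_{L^2(|x|\le2B)}\lesssim\delta$. So Lemma \ref{lem:hardy} and \eqref{eq:Wbounds} give
\[
 \|F\|_B\lesssim\big(B^{3/2}|\dot\theta|+B^{3/2}\tau^{-4/5}+B^{-1/2}\big)\delta,\qquad \|\la x\ra F_r\|\lesssim B^{-1}\delta.
\]
The time integrals of the squares of these quantities are $O(\tau^{3/5}\delta^2)$.

Let $\wti v(z)=\int e^{izt}\vec v(t)\,dt$ for $z\in\R$. This function has compact support in $x$, and
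$\Pi_c\wti v=R(z+i\eta)\big[(\calH-z)\wti v-i\eta\wti v\big]$ for $\eta>0$. Apply \eqref{eq:R2}, let $\eta\to0$, and use Plancherel's theorem
in $t$. The result is $\int\|\Pi_c\vec v\|_\loc^2\,dt\lesssim\tau^{3/5}\delta^2$. Where $\theta=1$, we have
$\|f-v\|_\loc\lesssim B^{-1}\delta$ by \eqref{eq:tail}, and the lemma follows.
\end{proof}

\section{Estimates for radiation of arbitrary size}\label{sec:large}

Define a unitary map by $(\calD_tv)(x)=(2it)^{-1/2}e^{ix^2/4t}v(x/2t)$. As in \cite{HN}, we use
\begin{equation}\label{eq:D}
 T_th=\calD_tT_{-1/4t}\hatt h,\qquad J_t\calD_tv=i\calD_tv',\qquad \calN(\calD_tv)=(2t)^{-1}\calD_t\calN(v),
\end{equation}
together with the elementary bounds
\begin{equation}\label{eq:Ts}
 \|(T_s-1)v\|\lesssim|s|^{1/2}\|v'\|,\qquad\|(T_s-1)v\|_\infty\lesssim|s|^{1/4}\|v'\|.
\end{equation}
The cubic Schr\"odinger equation for $\calD_tv$ is equation \eqref{eq:v} below with $F=0$. In that case
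$\frac d{dt}\|v'\|^2=\frac4t(\re\zeta,\im\zeta)$, where $\zeta=\bar vv'$. Estimating this term directly would
lose a factor $t^{C\|v\|_\infty^2}$. The next lemma loses only logarithms. It needs no bound on the source $F$ at the points of a
finite set $Z$, which will be the set of carrier frequencies of the solitons.

\begin{lem}\label{lem:large}
Let $\beta=1/40$ and $2\le\tau\le\tau'\le2\tau^{11/10}$. Let $Z\subset\R$ be finite and put $d(k)=\min(1,\dist(k,Z))$.
Assume that $v,F\in C([\tau,\tau'],H^1)$ satisfy
\begin{equation}\label{eq:v}
 i\partial_tv=-\frac{v''}{4t^2}-\frac{|v|^2v}{t}+F,
\end{equation}
and that, for all $t\in[\tau,\tau']$,
\begin{gather*}
 \|v\|_\infty\lesssim1,\qquad\|v'\|\lesssim\tau^\beta,\qquad\|d\,F\|\lesssim t^{-2}\tau^{2\beta},\\
 \big\||v(t)|-|v(\tau)|\big\|_\infty+\max_Z|v(t)|\lesssim\tau^{-1/8}.
\end{gather*}
Then $\zeta=\bar vv'$ satisfies
\[
 \Big|\int_\tau^{\tau'}(\re\zeta,\im\zeta)\,\frac{dt}t\Big|\lesssim\big(1+\|v'(\tau)\|^2\big)\log^3\tau.
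\]
\end{lem}

\begin{proof}
Put $\delta=\tau^{-1/4}$ and $K=\tau^{7/12}$. Choose a real $\varphi\in C_0^\infty(-1,1)$ such that the functions
$\varphi_n(k)=\varphi(k/\delta-n)$ satisfy $\sum_{n\in\mathbb Z}\varphi_n^2=1$. Write $\varphi_n\zeta=\zeta_n=\fa_n+i\fb_n$, so that
$(\re\zeta,\im\zeta)=\sum_n(\fa_n,\fb_n)$. If the support of $\varphi_n$ comes within distance $\delta$ of $Z$, then
$|v|\lesssim\tau^{-1/8+\beta}$ on it. These $n$ contribute $O(\tau^{-1/4+4\beta}\log\tau)=O(1)$ in total. From now on $n$ runs over the
other indices, for which $\|\varphi_nF\|_{\ell^2L^2}\lesssim\delta^{-1}t^{-2}\tau^{2\beta}$.

From \eqref{eq:v} one finds, in the sense of distributions,
\[
 i\partial_t\zeta=-\frac{\zeta''}{4t^2}-\frac2t|v|^2\re\zeta+\Big(\frac{|v'|^2}{2t^2}+\bar vF\Big)'-2\re(\bar Fv').
\]
With $\varrho_n=|v(\tau,n\delta)|^2$ this gives
\begin{equation}\label{eq:zetan}
 i\partial_t\zeta_n=-\frac{\zeta_n''}{4t^2}-\frac{2\varrho_n}t\fa_n+E_n,
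\end{equation}
where
\[
 E_n=-\frac2t(|v|^2-\varrho_n)\fa_n+\frac{2(\varphi_n'\zeta)'-\varphi_n''\zeta}{4t^2}
 +\varphi_n\Big(\frac{|v'|^2}{2t^2}+\bar vF\Big)'-2\varphi_n\re(\bar Fv').
\]
Let $\mathsf P_\le$ and $\mathsf P_>$ be the Fourier projections onto $|\eta|\le K$ and $|\eta|>K$, where $\eta$ is dual to $k$.

\emph{Low frequencies.} On the support of $\varphi_n$ we have $\big||v|^2-\varrho_n\big|\lesssim\tau^{-1/8+\beta}$. Using
$\|\mathsf P_\le f\|\lesssim K^{1/2}\|f\|_1$ and $K\ge\delta^{-1}$, we obtain
\begin{align*}
 \|\mathsf P_\le E_n\|_{\ell^2L^2}
 &\lesssim t^{-1}\tau^{-1/8+2\beta}+t^{-2}\tau^{2\beta}\big(K\delta^{-1}+K^{3/2}+K^{1/2}\delta^{-1}\tau^\beta\big)\\
 &\lesssim t^{-1}\tau^{-1/8+2\beta}.
\end{align*}
The time integral of this bound is $O(1)$. In Fourier variables, with $s=\log t$ and $\lambda=\eta^2/4t$, the homogeneous
part of \eqref{eq:zetan} is
\[
 \partial_s\hatt\fa=\lambda\hatt\fb,\qquad\partial_s\hatt\fb=(2\varrho_n-\lambda)\hatt\fa,\qquad\partial_s\lambda=-\lambda.
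\]
We claim that its propagator from $s_1$ to $s_2\ge s_1$ is $O(1+s_2-s_1)$, uniformly in $\eta$ and $n$. As long as
$\lambda\ge4\varrho_n+1$, the quantity $|\hatt\fb|^2+(1-2\varrho_n/\lambda)|\hatt\fa|^2$ is non-increasing. So it suffices to
consider data of size one at a time $s_1$ at which $\lambda\le4\varrho_n+1$. Let $a_*(s)=\max_{[s_1,s]}|\hatt\fa|$. Then
\[
 |\hatt\fb(s)|\lesssim1+(s-s_1)a_*(s),\qquad a_*(s)\lesssim1+\int_{s_1}^se^{s_1-s'}(s'-s_1)\,a_*(s')\,ds'.
\]
Gronwall's inequality gives $a_*\lesssim1$, which proves the claim. By Duhamel's formula,
$\|\mathsf P_\le\zeta_n(t)\|_{\ell^2L^2}\lesssim(1+\|v'(\tau)\|)\log\tau$. Hence the contribution of $\sum_n(\mathsf P_\le\fa_n,\fb_n)$ obeys the
bound in the lemma.

\emph{High frequencies.} The imaginary part of \eqref{eq:zetan} is $\partial_t\fa_n=-\fb_n''/4t^2+\im E_n$. Only the second
term of $E_n$ and $\varphi_n(\bar vF)'$ contribute to $\im E_n$. Therefore
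\[
 \|\partial_k^{-1}\mathsf P_>\im E_n\|_{\ell^2L^2}\lesssim t^{-2}\delta^{-1}\tau^{2\beta}.
\]
The quantity $Y=\sum_n\|\partial_k^{-1}\mathsf P_>\fa_n\|^2$ satisfies $Y\lesssim K^{-2}\tau^{2\beta}$, and
\[
 \frac1t\sum_n(\mathsf P_>\fa_n,\fb_n)=2t\dot Y+O\big(t^{-1}\tau^{-1/3+3\beta}\big).
\]
An integration by parts shows $|\int t\dot Y\,dt|\lesssim\tau'K^{-2}\tau^{2\beta}\lesssim\tau^{-1/60}$. So the high frequencies contribute $O(1)$.
\end{proof}

\section{The asymptotic stability}\label{sec:proof}

We now prove Theorem \ref{thm:main}. Implicit constants depend only on $\mu$, $\calP$ and $M$, and $t_0$ is
large. We fix $\alpha=1/50$.

\subsection{Modulation}
Given a decomposition $u=\Phi_\Lambda+w$ at time $t$, put
\begin{gather*}
 g_j=g_{p_j,y_j,\gamma_j},\qquad w_j=g_j^{-1}w,\qquad a_j=y_j-2p_jt,\\
 \ell=\sum_j\|w_j\|_\loc,\qquad X=1+\|J_tw\|+t\ell+\sum_j|a_j|.
\end{gather*}
The conservation laws give $\|w\|_{H^1}\lesssim1$. By \eqref{eq:comm} and Lemma \ref{lem:hardy}, we have
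$X\simeq1+\calX_t(\Lambda,w)$ and $[w_j]_t\lesssim X/t$. We fix the parameters by the conditions
\begin{equation}\label{eq:orth}
 (w_j,i\xi)=0\qquad\text{for all }\xi\in\Xi_{\omega_j},\ j=1,\dots,N.
\end{equation}
If $X\le t^\alpha$ and the $(\omega_j,p_j)$ are near $\calP$, then $|y_j-y_k|\gtrsim t$ for $j\ne k$. The Jacobian of \eqref{eq:orth}
with respect to $\Lambda$ is then, up to $O(t^{\alpha-1})$, block diagonal, and its blocks are invertible because $(\cdot,i\,\cdot)$ is
non-degenerate on $\Xi$. The second derivatives are bounded. At time $t_0$, \eqref{eq:orth} holds up to $O(t_0^{-99/100})$.
So it can be achieved by changing $\Lambda$ by $O(t_0^{-99/100})$. This changes $\hatt w$ by $O(t_0^{-99/100})$ in
$L^2\cap L^\infty$, and afterwards $X(t_0)\lesssim t_0^{1/100}$.

The implicit function theorem continues $\Lambda$ as a $C^1$ function of $t$ as long as
\begin{equation}\label{eq:boot}
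 X(t)\le t^\alpha,\qquad\|\hatt w(t)\|_\infty\le M+1,\qquad|\omega_j(t)-\omega_j(t_0)|+|p_j(t)-p_j(t_0)|\le t_0^{-1}.
\end{equation}
We assume \eqref{eq:boot} on an interval $[t_0,t_1]$ and improve all three bounds, with constants independent of $t_1$.

Let $h=T_{-t}w$ and, for $r\in I$, let $v_r=T_{-1/4(t+r)}\hatt h$. By \eqref{eq:D} and \eqref{eq:Ts},
\begin{equation}\label{eq:vr}
 T_rw=\calD_{t+r}v_r,\qquad\|v_r'\|=\|J_tw\|\le t^\alpha,\qquad\|v_r-\hatt h\|_{L^2\cap L^\infty}\lesssim t^{\alpha-1/4}.
\end{equation}
In particular $\|v_r\|_\infty\lesssim1$ and $\|T_rw\|_\infty\lesssim t^{-1/2}$.

A computation gives $(i\partial_t-P^2)g_j=g_j(i\partial_t-P^2-\omega_j-\calM_j)$, where
\[
 \calM_j=(\dot\gamma_j-p_j\dot y_j+p_j^2-\omega_j)+\dot p_j\,x+(2p_j-\dot y_j)P.
\]
Let $m$ be the sum over $j$ of $|\dot\omega_j|$ and of the moduli of the three coefficients of $\calM_j$. Expanding
$Q(\Phi_\Lambda+w)$ in \eqref{eq:GT}, we get
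\begin{equation}\label{eq:w0}
 (i\partial_t-P^2)w=-2Q(w)+\sum_jg_j\big(\calM_j\phi_{\omega_j}-i\dot\omega_j\partial_\omega\phi_{\omega_j}-W_{\omega_j}w_j-Q_j\big)-Q_{\mathrm{int}}.
\end{equation}
Here $Q_j=2\int T_{-r}\big(2U_r|T_rw_j|^2+\bar U_r(T_rw_j)^2\big)\mu(dr)$ with $U_r=T_r\phi_{\omega_j}$. The term $Q_{\mathrm{int}}$
collects all products which contain two different solitons, so that $\|g_1^{-1}Q_{\mathrm{int}}\|_\Sigma\lesssim t^{-4}$.
By Lemma \ref{lem:hardy} and $\|f\|_\infty^2\le\|f\|\,\|f'\|$,
\begin{equation}\label{eq:Qj}
 \|Q_j\|_\Sigma\lesssim\int\|\rho T_rw_j\|_\infty\|\rho T_rw_j\|_{H^1}\,\mu(dr)\lesssim\ell^{1/2}\,t^{3(\alpha-1)/2}.
\end{equation}

Now differentiate \eqref{eq:orth} and use \eqref{eq:w0}. The linear term $(L_{\omega_j}w_j,\xi)$ vanishes, since $L\Xi\subset i\Xi$.
The function $i\calM_j\phi+\dot\omega_j\partial_\omega\phi$ lies in $\Xi$, and its coordinates are the four quantities in the definition of
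$m$. So its pairings with $i\Xi$ control these quantities. Furthermore $(Q_j,\xi)=O(\ell^2)$ and $(Q(w_j),\xi)=O([w_j]_t^3)$. The terms
$(\calM_jw_j,\xi)$ and $(w_j,i\partial_t\xi)$ are $O(m\ell)$, and all terms involving another soliton are $O(t^{-4}(1+m))$. Hence
\begin{equation}\label{eq:m}
 m\lesssim\ell^2+t^{3\alpha-3}.
\end{equation}

As in \cite{BP,CG}, we freeze the frequencies at the final time. Put $\omega_j^*=\omega_j(t_1)$ and $p_j^*=p_j(t_1)$, and let
$L_j$, $W_j$, $V_{j,r}$ and $b_j$ be the objects of Section \ref{sec:linear} for $\omega=\omega_j^*$. Then \eqref{eq:w0} takes the form
\begin{equation}\label{eq:w}
 (i\partial_t-P^2)w=-2Q(w)+\sum_jg_j(F_j-W_jw_j),
\end{equation}
where, by \eqref{eq:Wbounds} and \eqref{eq:Qj},
\begin{equation}\label{eq:Fj}
 \|F_j\|_\Sigma\lesssim\ell^{1/2}t^{3(\alpha-1)/2}+m+|\omega_j-\omega_j^*|\,t^{\alpha-1}+t^{-4}.
\end{equation}

\subsection{Decay near the solitons}
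Since $\ell\le t^{\alpha-1}$, the bounds \eqref{eq:m} and \eqref{eq:Fj} give $m\lesssim t^{2\alpha-2}$,
$|\omega_j-\omega_j^*|\lesssim t^{2\alpha-1}$, and $\|F_j\|_\Sigma\lesssim t^{3\alpha-2}$. In the frame of the $j$-th soliton, \eqref{eq:w} reads
$i\partial_tw_j=L_jw_j+E_j$, with
\[
 E_j=(\omega_j-\omega_j^*+\calM_j)w_j-2Q(w_j)+F_j+\sum_{k\ne j}g_j^{-1}g_k(F_k-W_kw_k).
\]
We claim that
\begin{equation}\label{eq:Ej}
 \sup_{r\in I}\|\la x\ra^{-1}T_rE_j\|\lesssim t^{3\alpha-2}.
\end{equation}
The first term contributes $O\big(|\omega_j-\omega_j^*|\,[w_j]_t+m\|w\|_{H^1}\big)$. For the second, $|J_t\calN(f)|\le3|f|^2|J_tf|$
and Lemma \ref{lem:hardy} give $[Q(w_j)]_t\lesssim t^{-1}[w_j]_t$. For the sum, $|T_rg_j^{-1}g_kf|$ is a translate of $|T_rf|$
by a distance $\gtrsim t$, so that $\|\la x\ra^{-1}T_rg_j^{-1}g_kf\|\lesssim t^{-1}\|f\|_\Sigma$. With \eqref{eq:Wbounds} this proves \eqref{eq:Ej}.

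Thus Lemma \ref{lem:decay} applies to $w_j$ with $\delta=C\tau^{\alpha-1}$. By \eqref{eq:orth}, the projection $\Pi_d$ for $\omega_j^*$ satisfies
\begin{equation}\label{eq:Pid}
 \|\Pi_d\vec w_j\|_\loc\lesssim|\omega_j-\omega_j^*|\,\|w_j\|_\loc,\quad\text{and hence}\quad\|\Pi_c\vec w_j\|_\loc\simeq\|w_j\|_\loc.
\end{equation}
Put $\nu(t):=t^{1-\alpha}\ell(t)+t^{-1/5}$. We have shown that $\nu\lesssim1$, and that $\int\nu^2\,dt\lesssim\tau^{3/5}$ on
$[\tau,\min(2\tau,t_1)]$. H\"older's inequality and dyadic summation give
\begin{equation}\label{eq:nu}
 \int_t^{t_1}s^{\kappa-1}\nu(s)^q\,ds\lesssim t^{\kappa-q/5}\qquad\text{if }0<q\le2\text{ and }\kappa<q/5.
\end{equation}
By \eqref{eq:m} we have $m\lesssim t^{2\alpha-2}\nu^2$. Therefore
\begin{equation}\label{eq:mint}
 \int_t^{t_1}s\,m(s)\,ds\lesssim t^{-1/3},\qquad\int_t^{t_1}\ell(s)\,ds\lesssim t^{-1/6}.
\end{equation}
Since $|\dot a_j|\lesssim tm$, it follows from this and \eqref{eq:Fj} that
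\begin{equation}\label{eq:improved}
\begin{gathered}
 |\omega_j-\omega_j^*|+|p_j-p_j^*|\lesssim t^{-4/3},\qquad|a_j(t)-a_j(t_1)|\lesssim t^{-1/3},\\
 \|F_j\|_\Sigma\lesssim t^{2\alpha-2}\nu^{1/2}.
\end{gathered}
\end{equation}
This improves the third bound in \eqref{eq:boot}.

\subsection{The radiation: Fourier space}
By \eqref{eq:w} and \eqref{eq:D},
\begin{equation}\label{eq:h}
 i\partial_t\hatt h=-\int\frac{T_{1/4(t+r)}\calN(v_r)}{t+r}\,\mu(dr)+e^{itk^2}\sum_j\big(g_j(F_j-W_jw_j)\big)^{\wedge}.
\end{equation}
In $L^2\cap L^\infty$, the first term equals $-t^{-1}\calN(\hatt h)+O(t^{3\alpha-5/4})$ by \eqref{eq:Ts} and \eqref{eq:vr}. The
second is $O(\ell+t^{2\alpha-2})$ by \eqref{eq:Wbounds} and \eqref{eq:improved}. Hence
\begin{equation}\label{eq:ode}
 i\partial_t\hatt h=-t^{-1}|\hatt h|^2\hatt h+H,\qquad\int_t^{t_1}\|H(s)\|_{L^2\cap L^\infty}\,ds\lesssim t^{-1/6}.
\end{equation}
The cubic term does not change $|\hatt h|=|\hatt w|$. So, for $t_0\le t\le t'\le t_1$,
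\begin{equation}\label{eq:modulus}
 \big\||\hatt w(t')|-|\hatt w(t)|\big\|_{L^2\cap L^\infty}\lesssim t^{-1/6}.
\end{equation}
This improves the second bound in \eqref{eq:boot}.

\begin{lem}\label{lem:apply}
Let $\zeta_r=\bar v_rv_r'$. If $t_0\le\tau\le\tau'\le\min(t_1,\tau^{11/10})$, then, uniformly in $r\in I$,
\[
 \Big|\int_\tau^{\tau'}(\re\zeta_r,\im\zeta_r)\,\frac{dt}{t+r}\Big|\lesssim X(\tau)^2\log^3\tau.
\]
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:large} to $v_r$, with time variable $t+r$ and $Z=\{p_1^*,\dots,p_N^*\}$. Note that
$t^\alpha\le\tau^\beta$. By \eqref{eq:h}, equation \eqref{eq:v} holds with
\[
 F=\int\Big(\frac{\calN(v_r)}{t+r}-\frac{T_{1/4(t+r')-1/4(t+r)}\calN(v_{r'})}{t+r'}\Big)\mu(dr')
 +\sum_j\calD_{t+r}^{-1}T_rg_j(F_j-W_jw_j).
\]
The integral is $O(t^{\alpha-2})$ in $L^2$, by \eqref{eq:Ts} with $s=O(t^{-2})$. By \eqref{eq:improved} we have
$|y_j-2(t+r)p_j^*|\lesssim t^\alpha$, and so
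\[
 \|(k-p_j^*)\calD_{t+r}^{-1}T_rg_jf\|\lesssim t^{\alpha-1}\|f\|_\Sigma.
\]
Thus $\|d\,F\|\lesssim t^{2\alpha-2}$. For the same reason Lemma \ref{lem:hardy} gives
$|v_r(p_j^*)|\lesssim t^{1/2+\alpha}[w_j]_t\lesssim t^{2\alpha-1/2}$. The other hypotheses follow from \eqref{eq:vr} and \eqref{eq:modulus}.
\end{proof}

\subsection{The radiation: real space}
The pseudoconformal functional is
\[
 \calK:=\|J_tw\|^2+\sum_j\Big(4t^2\,b_j(w_j,w_j)-4\int(2tr+r^2)\,(T_rw_j,V_{j,r}T_rw_j)\,\mu(dr)\Big).
\]
The last term is of lower order. It is needed because $T_r$ shifts the time in $J_t$.

\begin{lem}\label{lem:coercive}
We have $|\calK|\lesssim X^2$ and $X^2\lesssim|\calK|+1+\sum_ja_j^2$.
\end{lem}

\begin{proof}
By \eqref{eq:b1},
\begin{equation}\label{eq:Kdiff}
 \big|\calK-\|J_tw\|^2\big|\lesssim t^2\ell^2,
\end{equation}
which gives the first bound. Let $B=t^{1/8}$. Define $\chi$ to be $1$ for $|x|\le B$, to be $2-\log|x|/\log B$ for
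$B\le|x|\le B^2$, and to be $0$ elsewhere. On $|x|\le B^2$ we write $2tPw_j=(x+a_j)w_j-g_j^{-1}J_tw$. There the first term has
$L^2$ norm $O(B^4[w_j]_t)=O(t^{-1/2}X)$. Also $t\|\chi'w_j\|\lesssim X/\log t$ by \eqref{eq:hardy}. The intervals $|x-y_j|\le B^2$ are
disjoint, so
\[
 \|J_tw\|^2\ge4t^2\sum_j\|(\chi w_j)'\|^2-o(X^2),
\]
where $o(\cdot)$ refers to $t_0\to\infty$. By \eqref{eq:tail}, replacing $w_j$ by $\chi w_j$ in $t^2b_j(w_j,w_j)$ or in $t^2\|\Pi_c\vec w_j\|_\loc^2$
costs $o(X^2)$. The last term of $\calK$ is $O(X^2/t)$. Now \eqref{eq:b2} and \eqref{eq:Pid} give
$\calK\ge c\,t^2\ell^2-o(X^2)$ for some $c>0$. Together with \eqref{eq:Kdiff} this proves the second bound.
\end{proof}

\begin{lem}[Pseudoconformal law]\label{lem:law}
For $t_0\le\tau\le\tau'\le t_1$,
\[
 \calK(\tau')-\calK(\tau)=4\int\!\!\int_\tau^{\tau'}(\re\zeta_r,\im\zeta_r)\,\frac{dt}{t+r}\,\mu(dr)+O(1).
\]
\end{lem}

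\begin{proof}
We may assume $u(t_0)\in\Sigma^2$. Indeed, on $[t_0,t_1]$ the solution and the parameters depend continuously on
$u(t_0)\in\Sigma$, and doubling the right hand sides of \eqref{eq:boot} only changes our constants.

The operator $J_t$ commutes with $i\partial_t-P^2$. So $\frac d{dt}\|J_tw\|^2=-2(J_tw,iJ_tG)$, where $G$ is the right hand side of \eqref{eq:w}.
By \eqref{eq:comm} and \eqref{eq:D}, the term $-2Q(w)$ contributes
\[
 \int\frac2{t+r}\big(v_r',i\calN(v_r)'\big)\,\mu(dr)=\int\frac4{t+r}(\re\zeta_r,\im\zeta_r)\,\mu(dr).
\]
The term $g_jF_j$ contributes $O(Xt\|F_j\|_\Sigma)=O(t^{3\alpha-1}\nu^{1/2})$.

Now fix $j$, and write $f_r=T_rw_j$ and $q_r=\big(f_r',i(V_{j,r}f_r)'\big)$. Since $J_{t+r}+a_j=x+a_j-2(t+r)P$, the term $-g_jW_jw_j$
contributes
\[
 2\int\big((J_{t+r}+a_j)f_r,\,i(J_{t+r}+a_j)V_{j,r}f_r\big)\mu(dr)=8\int(t+r)^2q_r\,\mu(dr)+O\big(t^{1+\alpha}\ell\,[w_j]_t\big).
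\]
On the other hand, $i\partial_tw_j=L_jw_j+E_j$. Hence \eqref{eq:b1}, \eqref{eq:b3} and \eqref{eq:Ej} give
\begin{align*}
 \frac d{dt}b_j(w_j,w_j)&=-2\int q_r\,\mu(dr)+O(\ell\,t^{3\alpha-2}),\\
 \frac d{dt}(f_r,V_{j,r}f_r)&=2q_r+O\big(\|\rho f_r\|\,t^{\alpha-1}\big).
\end{align*}
Differentiating the explicit factors of $t$ in $\calK$ gives $O(t\ell^2)$. The terms containing $q_r$ cancel, because
$(t+r)^2=t^2+(2tr+r^2)$. Since $\ell\le t^{\alpha-1}\nu$ and $\nu\lesssim1$, all errors are $O(t^{4\alpha-1}\nu^{1/2})$. As $4\alpha<1/10$, their
integral is $O(1)$ by \eqref{eq:nu}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}
Let $t\in[t_0,t_1]$ and $\tau=\max(t_0,t^{10/11})$. Lemmas \ref{lem:apply}, \ref{lem:coercive} and \ref{lem:law}, together with the
bound on $a_j$ in \eqref{eq:improved}, give
\[
 X(t)\le C(\log t)^{3/2}X(\tau).
\]
After $O(\log\log t)$ iterations we arrive at $t_0$. Therefore
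\begin{equation}\label{eq:Xfinal}
 X(t)\le t_0^{1/100}\,e^{C(\log\log t)^2}.
\end{equation}
If $t_0$ is large, this is at most $t^\alpha/2$. All three bounds in \eqref{eq:boot} have now been improved. So they hold
for all $t\ge t_0$, and so do the estimates derived from them. This proves (iii) in Definition \ref{def:resolve}.

By \eqref{eq:improved}, $\omega_j$ and $p_j$ converge at the rate $t^{-4/3}$, and $a_j$ converges at the rate $t^{-1/3}$. Hence
$y_j-2p_j^+t=a_j+2t(p_j-p_j^+)$ converges at the rate $t^{-1/3}$. Moreover
\[
 \dot\gamma_j=\omega_j+p_j^2+O(m)=\omega_j^++(p_j^+)^2+O(t^{-4/3}+m).
\]
This gives (i) and the first bound in \eqref{eq:close}.

By \eqref{eq:modulus}, $|\hatt h(t)|=A_0+O(t^{-1/6})$ in $L^2\cap L^\infty$ for some continuous $A_0$. Then \eqref{eq:ode} shows that
$e^{-iA_0^2\log t}\,\hatt h(t)=A+O(t^{-1/6})$ in $L^2\cap L^\infty$, where $A$ is continuous and $|A|=A_0$. Together with \eqref{eq:vr} for $r=0$,
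this is the expansion in (ii). The second bound in \eqref{eq:close} follows from \eqref{eq:modulus}. Finally, we evaluate the expansion at
$x=y_j(t)$. Since $|w(t,y_j)|\lesssim t^{\alpha-1}$ and $y_j/2t\to p_j^+$, we get $A(p_j^+)=0$. \qed

\appendix
\section{Proof of Proposition \ref{prop:regular}}\label{app}

The scaling $\phi(x)=\sqrt\omega\,\wti\phi(\sqrt\omega x)$ replaces $\omega$ by $1$ and $\mu$ by its image under $r\mapsto\omega r$. So we
work at, or near, $\omega=1$, and assume
\[
 I\subset[-\veps,\veps],\qquad s:=\int r^2\mu(dr)\in(0,\veps^2],
\]
with $\veps$ small. In this appendix all implicit constants are independent of $\mu$. A superscript $0$ refers to $\mu=\delta_0$, for
which the solitons are $S_\omega=\sqrt\omega\sech(\sqrt\omega x)$. We write $S=S_1$. On real functions $L^0$ acts as $L_+=P^2+1-6S^2$. We use
two results of Weinstein \cite{W}: the kernel of $L^0$ is spanned by $iS$ and $S'$, and \eqref{eq:R1} holds for $L^0$.

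\subsection{The solitons}
By interpolation, $\|(T_r-1)f\|_{\Sigma^n}\lesssim|r|^{1/2}\|f\|_{\Sigma^{n+1}}$. The operator $(P^2+\omega)^{-1}$ commutes with $T_r$, and the map
$(f_1,f_2,f_3)\mapsto(P^2+\omega)^{-1}(f_1\bar f_2f_3)$ is bounded from $(\Sigma^n)^3$ to $\Sigma^{n+1}$ for $n\ge1$. Hence
$(P^2+\omega)^{-1}(Q-\calN)$ has norm $O(\veps^{1/2})$ as a trilinear map on $\Sigma^2$. Similarly, $Q-\calN$ has norm $O(\veps^{1/2})$ as a
trilinear map from $H^1$ to $H^{-1}$.

For even $\phi\in\Sigma^2$ and real $\lambda$, consider the system
\[
 \phi=(P^2+\omega)^{-1}\big(2Q(\phi)+i\lambda\phi\big),\qquad(\phi,iS_\omega)=0.
\]
For $\mu=\delta_0$, its linearization at $(S_\omega,0)$ is an injective Fredholm operator of index zero. So for small $\veps$
there is a locally unique solution. It is smooth in $\omega$, and $(\phi,\partial_\omega\phi)$ is $O(\veps^{1/2})$ close to
$(S_\omega,\partial_\omega S_\omega)$. Since $\la\phi,Q(\phi)\ra$ is real, $\lambda=0$, and $\phi$ solves \eqref{eq:sol}. The gain from $\Sigma^n$ to $\Sigma^{n+1}$ shows that
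$\phi$ is smooth in $\omega$ with values in $\calS$, with uniform bounds. By local uniqueness the construction is compatible with scaling, so it
defines the whole family. The inequality $\partial_\omega\|\phi\|^2>0$ and the bound \eqref{eq:R1} follow by perturbation from $\mu=\delta_0$.

For the claim on minimizers, rescale the mass to $2$, so that small mass corresponds to $\veps\to0$. In this limit, minimizers $f$
form a minimizing sequence for the energy with $\mu=\delta_0$. By \cite{CL}, such a sequence converges to $S$ in $H^1$, modulo phase and
translation. The Lagrange multipliers $\omega$ then tend to $1$. Adjust phase and translation so that $f-\phi_\omega$ is orthogonal to $iS$
and $S'$. Subtracting the two equations gives $\|L^0(f-\phi_\omega)\|_{H^{-1}}=o(1)\|f-\phi_\omega\|_{H^1}$. Hence $f=\phi_\omega$.

\subsection{The resonance}
From now on $\omega=1$. Let $n=|T_rf|^2$ and $j=\im(\overline{T_rf}\,\partial_xT_rf)$. The free evolution satisfies $\partial_rn=-2j'$ and
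$\partial_r^2n=(4|\partial_xT_rf|^2-n'')''$. Therefore, with $n$ and $j$ taken at $r=0$,
\begin{equation}\label{eq:G}
 \calG(f):=\tfrac12\partial_r^2\|T_rf\|_4^4\big|_{r=0}=\int\big(4(j')^2+4n''|f'|^2-(n'')^2\big)\,dx.
\end{equation}
For real $f$ this reduces to
\begin{equation}\label{eq:Greal}
 \calG(f)=4\int\big((f')^4-f^2(f'')^2\big)\,dx.
\end{equation}
Since $\mu$ has mean zero and $\int|r|^3d\mu\le s\veps$, Taylor's formula gives $Q(f)=\calN(f)+\frac s4\nabla\calG(f)+O(s\veps)$ in $\calS$,
for $f$ in a bounded subset of $\calS$. Let $\phi^{(1)}=\frac12L_+^{-1}\nabla\calG(S)$, which is real and even. Then $S+s\phi^{(1)}$ solves \eqref{eq:sol}
up to $O(s\veps)$. The construction above gives
\begin{equation}\label{eq:phi1}
 \phi=S+s\phi^{(1)}+O(s\veps)\quad\text{in }\calS.
\end{equation}

The linearized integrable equation has explicit solutions, see \cite{Kaup}. One checks by differentiation that
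\begin{equation}\label{eq:Psik}
 \Psi_\kappa=e^{-\kappa x}\begin{pmatrix}(\kappa+\tanh x)^2\\-S^2\end{pmatrix}
 \quad\text{solves}\quad\calL^0\Psi_\kappa=(1-\kappa^2)\sigma_3\Psi_\kappa
\end{equation}
for every $\kappa\in\C$. The bounded solution $\Psi:=\Psi_0$ is the resonance. It is a constant vector plus a Schwartz function, and $\calT_r$ fixes constants.

\begin{lem}\label{lem:sign}
There is a Schwartz function $\Theta$, independent of $\mu$, such that
\[
 (\calL-\sigma_3)\Psi=s\Theta+O(s\veps)\ \text{ in }\calS,\qquad\Gamma:=\la\Theta,\Psi\ra=\frac{224}{15}.
\]
\end{lem}

\begin{proof}
We have $(\calL-\sigma_3)\Psi=(\calW^0-\calW)\Psi$, so the expansion follows from \eqref{eq:phi1} and Taylor's formula in $r$. Let
$a=1-2S^2$, and let $\mathbf i$ be the constant function with value $i$. Then $\Psi=2^{-1/2}(\vec a-i\,\vec{\mathbf i}\,)$, and so
\[
 \la\Psi,\calW\Psi\ra=\tfrac12\big((a,Wa)+(\mathbf i,W\mathbf i)\big).
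\]
The form of $W$ is half the second variation of $\int\|T_rf\|_4^4\,\mu(dr)$ at $\phi$. The change $s\phi^{(1)}$ of the soliton adds
$s\int(12a^2+4)S\phi^{(1)}=\frac s2\calG'(S)[Y]$ to $(a,Wa)+(\mathbf i,W\mathbf i)$, where $L_+Y=(12a^2+4)S$. Hence
\begin{equation}\label{eq:Gamma}
 \Gamma=-\tfrac14\big(\calG''(S)[a,a]+\calG''(S)[\mathbf i,\mathbf i]+\calG'(S)[Y]\big).
\end{equation}
From $L_+S=-4S^3$, $L_+S^3=-8S^3+6S^5$ and $L_+(S+xS')=-2S$ we find
\[
 Y=8S^3-4S-8(S+xS').
\]

Write $y=S^2$. Then $(S')^2=y(1-y)$ and $S''=S(1-2y)$, and for $l=1,\dots,5$ the integral $\int y^l\,dx$ equals
$2,\frac43,\frac{16}{15},\frac{32}{35},\frac{256}{315}$. From \eqref{eq:G} and \eqref{eq:Greal},
\begin{align*}
 \calG''(S)[\mathbf i,\mathbf i]&=8\int y(1-2y)^2\,dx=\tfrac{2352}{315},\\
 \calG''(S)[a,a]&=4\int\big(12(S'a')^2-2(aS'')^2-8SS''aa''-2(Sa'')^2\big)\,dx\\
 &=4\int(-2y+80y^2-336y^3+704y^4-512y^5)\,dx=-\tfrac{35504}{315},\\
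 \calG'(S)[S^3]&=4\int(-8y^3+44y^4-44y^5)\,dx=-\tfrac{5120}{315},\\
 \calG(S)&=4\int(2y^3-3y^4)\,dx=-\tfrac{768}{315}.
\end{align*}
Homogeneity gives $\calG'(S)[S]=4\calG(S)$, and scaling gives $\calG'(S)[S+xS']=7\calG(S)$. Thus
$\calG'(S)[Y]=8\calG'(S)[S^3]-72\calG(S)=\frac{14336}{315}$. The sum in \eqref{eq:Gamma} is $-\frac{18816}{315}=-\frac{896}{15}$.
\end{proof}

\subsection{The resolvent bound}
It remains to prove \eqref{eq:R2}. We do so with a constant $O(s^{-1})$, which is locally uniform in $\omega$ once the scaling is undone.
We may assume that $F$ is a Schwartz function. Let $0<|\im z|\le1$.

\emph{Small $z$.} For $\psi=R(z)f$, the bound \eqref{eq:R1} gives
\[
 \|\psi\|_{H^1}^2\lesssim\la\psi,\calL\psi\ra\lesssim|z|\,\|\psi\|^2+\|\psi\|_{H^1}\|f\|_{H^{-1}}.
\]
Since $L^1\subset H^{-1}$, this proves \eqref{eq:R2} for $|z|\le c_0$, where $c_0>0$ is a small universal constant.

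For $|z|\ge c_0$ we can drop the projection, because $\calT_{r'}\Pi_c\calT_{-r'}$ is bounded on $L^1$. So let
\[
 (\calL-z\sigma_3)\psi=\calT_{-r'}F,\qquad\fn:=\sup_{r\in I}\|\rho\calT_r\psi\|.
\]
Here $\psi$ is a Schwartz function, and we have to show $\fn\lesssim s^{-1}\|F\|_1$. Let $\kappa=\sqrt{1-z}$ and $\wti\kappa=\sqrt{1+z}$ have positive
real parts, and let $e_\kappa=e^{-\kappa|x|}/2\kappa$. The operator $G_0=(P^2+1-z\sigma_3)^{-1}$ is convolution with $\diag(e_\kappa,e_{\wti\kappa})$, and
\begin{equation}\label{eq:psi}
 \psi=\calT_{-r'}G_0F+\int\calT_{-r}G_0\calV_r\calT_r\psi\,\mu(dr),\qquad\|\calV_r\calT_r\psi\|_1\lesssim\fn.
\end{equation}
Since $e_\kappa''=\kappa^2e_\kappa-\delta_0$, we have $T_re_\kappa=e^{ir\kappa^2}e_\kappa-i\int_0^re^{i(r-\eta)\kappa^2}T_\eta\delta_0\,d\eta$.
As $|T_\eta\delta_0|=(4\pi|\eta|)^{-1/2}$, this shows
\begin{equation}\label{eq:Te}
 \|T_re_\kappa-e^{ir\kappa^2}e_\kappa\|_\infty\lesssim|r|^{1/2}\qquad\text{for }|r|\le1,\ |\im\kappa^2|\le1.
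\end{equation}

\emph{Large $z$.} By \eqref{eq:psi} and \eqref{eq:Te}, $\fn\lesssim(|z|^{-1/2}+\veps^{1/2})(\fn+\|F\|_1)$ for $|z|\ge2$. This settles the range
$|z|\ge z_0$, where $z_0$ is a large universal constant.

\emph{Comparison with the integrable problem.} Let $c_0\le|z|\le z_0$, and define
\[
 \wti\psi:=G_0\Big(F+\int\calV_r\calT_r\psi\,\mu(dr)\Big),\qquad\wti F:=(\calL^0-z\sigma_3)\wti\psi,\qquad\fe:=\veps^{1/2}(\fn+\|F\|_1).
\]
In this range \eqref{eq:Te} gives $\|(\calT_r-1)G_0\|_{L^1\to L^\infty}\lesssim|r|^{1/2}$, uniformly up to $z=\pm1$. Moreover
$\wti F-F=\int\big((\calV_r-\calW^0)\calT_r\psi+\calW^0(\calT_r\psi-\wti\psi)\big)\mu(dr)$. Hence, by \eqref{eq:psi} and \eqref{eq:phi1},
\begin{equation}\label{eq:compare}
 \sup_{r\in I}\|\calT_r\psi-\wti\psi\|_\infty+\|\la x\ra(\wti F-F)\|_1\lesssim\fe,\qquad\int\psi\,dx=\int\wti\psi\,dx.
\end{equation}
The kernel $G$ of $(\calL^0-z\sigma_3)^{-1}$ is given, for $x>x'$, by
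\begin{equation}\label{eq:Green}
 G(x,x')=G(x',x)^{\mathsf T}=\frac1{z^2}\Big(\frac{\Psi_\kappa(x)\Psi_{-\kappa}(x')^{\mathsf T}}{2\kappa}
 +\sigma_1\frac{\Psi_{\wti\kappa}(x)\Psi_{-\wti\kappa}(x')^{\mathsf T}}{2\wti\kappa}\sigma_1\Big).
\end{equation}
Indeed, by \eqref{eq:Psik} this is a decaying solution of the homogeneous equation off the diagonal. Substituting the explicit formulas shows that
it is continuous at $x=x'$, and that $-\partial_xG$ jumps there by the identity matrix.

If $|\kappa|,|\wti\kappa|\ge1/2$, then $G$ is bounded. In that case \eqref{eq:compare} gives $\fn\lesssim\fe+\|F\|_1$, and hence $\fn\lesssim\|F\|_1$.

\emph{The thresholds.} By the symmetry $\psi\mapsto\sigma_1\bar\psi$, $z\mapsto-\bar z$, only the case $|\kappa|\le1/2$ remains. Then \eqref{eq:Green} gives
\[
 G(x,x')=\frac{e^{-\kappa|x'|}}{2\kappa}\Psi(x)\Psi(x')^{\mathsf T}+O(\la x\ra).
\]
With $c:=(2\kappa)^{-1}\int e^{-\kappa|x|}\Psi^{\mathsf T}\wti F\,dx$, we conclude from \eqref{eq:compare} that
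\begin{equation}\label{eq:c}
 \sup_{r\in I}\|\rho(\calT_r\psi-c\Psi)\|\lesssim\fe+\|F\|_1,\qquad\la\Psi,\wti F\ra=2\kappa c+O\big(|\kappa|\,\fe+\|F\|_1\big).
\end{equation}
To determine $c$, pair the equations for $\psi$ and for $\wti\psi$ with $\Psi$. Since $1-z=\kappa^2$,
\[
 \la\calT_{r'}\Psi,F\ra=\la(\calL-\sigma_3)\Psi,\psi\ra+\kappa^2\la\sigma_3\Psi,\psi\ra,\qquad\la\Psi,\wti F\ra=\kappa^2\la\sigma_3\Psi,\wti\psi\ra.
\]
Because $\Psi$ is a constant plus a Schwartz function, \eqref{eq:compare} gives $\la\sigma_3\Psi,\psi-\wti\psi\ra=O(\fe)$. By Lemma \ref{lem:sign} and
\eqref{eq:c}, we have $\la(\calL-\sigma_3)\Psi,\psi\ra=\Gamma sc+O(s\fe+\|F\|_1)$. Altogether,
\[
 |\Gamma s+2\kappa|\,|c|\lesssim(s+|\kappa|)\,\fe+\|F\|_1.
\]
This is where the sign of $\Gamma$ is needed. Since $\Gamma>0$ and $\re\kappa>0$, we have $|\Gamma s+2\kappa|\gtrsim s+|\kappa|$. So
$|c|\lesssim\fe+s^{-1}\|F\|_1$, and \eqref{eq:c} yields $\fn\lesssim\veps^{1/2}\fn+s^{-1}\|F\|_1$. For $\veps$ below a universal constant, the first
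term on the right can be absorbed. This proves \eqref{eq:R2} and Proposition \ref{prop:regular}. \qed

\end{document}
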